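\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Prime and almost prime orbits]{On prime and almost prime orbits of systems with zero topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
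We study orbits sampled at primes and at almost primes. It is shown that every bounded sequence of polynomial complexity has a positive level of distribution. Hence, in a system of polynomial complexity, an orbit which is equidistributed along all arithmetic progressions is dense along the integers with a bounded number of prime factors, and its limit measures along the primes have bounded density. No rate of mixing or of equidistribution is needed. This applies to every dense unipotent orbit in a homogeneous space of finite volume, and to every interval exchange whose powers are uniquely ergodic. We also show that the Hardy--Littlewood conjecture implies equidistribution of these orbits along the primes, and we prove unconditional prime number theorems for minimal null systems and for graph maps with zero topological entropy.
\end{abstract}
\maketitle

\section{Introduction}
Given a topological dynamical system $(X,f)$ and a point $x\in X$, put
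\[
\nu_{x,N}=\frac1{\pi(N)}\sum_{p\le N}\delta_{f^p(x)},
\]
where $p$ runs over the primes. We say that $x$ \emph{satisfies the prime number theorem} if these measures converge.

Questions of this kind are the background of Sarnak's conjecture \cite{S09} that the M\"obius function is disjoint from all systems with zero topological entropy. Li, Oprocha, Yang and Zeng \cite{LOYZ} verified that conjecture for graph maps, and much more is now known about the M\"obius function (see e.g.\ \cite{FH,HXY,OAI}). However, a bound $o(N)$ says nothing about a set of density $1/\log N$, and for primes zero entropy is not enough. The indicator of the primes generates a zero entropy subshift whose only invariant measure is the mass at the zero sequence, and the prime number theorem fails even for some regular Toeplitz subshifts \cite{FKL}. It is known for special families, such as nilsystems \cite{GT12}, primitive automatic sequences \cite{Mu} and uniquely ergodic analytic skew products on the two-torus \cite{KLR}. The following is the best known test case (see \cite{SU}).

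\begin{conj}
Let $\Gamma$ be a lattice in $\mathrm{SL}_2(\R)$. Every non-periodic horocycle orbit in $\mathrm{SL}_2(\R)/\Gamma$ is equidistributed along the primes.
\end{conj}

For $\Gamma=\mathrm{SL}_2(\Z)$, Sarnak and Ubis \cite{SU} proved that the limit measures along the primes have density at most $10$, and that the orbit is dense along almost primes. Streck \cite{St} extended the non-concentration result to other lattices, and McAdam \cite{Mc} treated almost primes in horospherical flows. For $\mathrm{SL}_2(\Z)$ and for cocompact arithmetic lattices, Forni, Kanigowski and Radziwi\l\l{} \cite{FKR} proved equidistribution along products of two primes. These results rest on equidistribution theorems with a polynomial rate, which control the orbit along the multiples of $d$ for $d$ up to a power of $N$.

The main purpose of this paper is to show that such control follows from a bound on complexity alone. Let $r(n,\eps)$ be the least cardinality of an $(n,\eps)$-spanning set. We say that $(X,f)$ has \emph{polynomial complexity with exponent $C$} if there is $K$ such that
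\[
r(n,\eps)\le K\eps^{-K}n^C\qquad(n\ge1,\ 0<\eps\le1).
\]
Examples are subshifts with $O(n^C)$ words of length $n$, and smooth maps of compact manifolds whose derivatives grow polynomially under iteration. A point $x$ is \emph{totally generic} for a measure $\nu$ if $(f^{qn+b}(x))_{n}$ is equidistributed with respect to $\nu$ for all $q\ge1$ and $b\ge0$. In a uniquely ergodic system with a totally ergodic measure, every point has this property.

\begin{thm}\label{thm:main}
Let $(X,f)$ have polynomial complexity with exponent $C$, and let $k$ be the least even integer greater than $2C$. Put $\kappa=2k$. If $x$ is totally generic for $\nu$, then:
\begin{enumerate}
\item every limit point of $(\nu_{x,N})$ is a probability measure bounded by $\kappa\nu$;
\item if $U$ is open and $\nu(U)>0$, then for large $N$ there are $\gg N/\log N$ integers $n\le N$ with at most $\kappa$ prime factors such that $f^n(x)\in U$;
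\item if $z=z(N)\to\infty$ and $\log z=o(\log N)$, then the points $f^n(x)$, where $n\le N$ has no prime factor up to $z$, become equidistributed with respect to $\nu$.
\end{enumerate}
\end{thm}

Prime factors are counted with multiplicity. The proof needs neither compactness nor continuity, and gives a form of Ratner's theorem along almost primes.

\begin{thm}\label{thm:unip}
Let $G$ be a connected Lie group, $\Gamma$ a lattice in $G$, and $u$ an element of an $\Ad$-unipotent one-parameter subgroup. Let $m_1,m_2,\dots$ be the sizes of the Jordan blocks of $\Ad u$, and put $J=\sum_j m_j(m_j-1)/2$. If the orbit $(u^nx)$ is dense in $G/\Gamma$, then conclusions \textup{(1)--(3)} hold for it, with $\nu$ the Haar measure and $\kappa=4J+8$. If $G/\Gamma$ is compact, one can take $\kappa=4J+4$.
\end{thm}

The constant depends neither on $\Gamma$ nor on $x$. For horocycle flows it is $20$, or $16$ in the compact case, so for the lattices of \cite{SU,FKR} those papers give more. We know of no earlier result of this kind which covers all unipotent flows.

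\begin{thm}\label{thm:iet}
Let $f$ be an interval exchange transformation all of whose powers are uniquely ergodic. Then conclusions \textup{(1)--(3)} hold for every point, with $\nu$ the Lebesgue measure and $\kappa=8$.
\end{thm}

The hypothesis holds for almost every irreducible exchange \cite{Ma,V82,V84}. For typical exchanges one could also run a sieve on the quantitative weak mixing of \cite{AFS}, with constants depending on the rate. Here no Diophantine condition is involved.

All three theorems come from one inequality. Below, $c_q$ is the Ramanujan sum, $\varphi$ is Euler's function, and $\cP(C,K)$ is the class of sequences of polynomial complexity from Definition~\ref{def:P}.

\begin{thm}\label{thm:level}
Let $k>2C$ be an even integer and let $0<\theta<1/k$. There is $\delta>0$ such that, for all $a\in\cP(C,K)$ and all $N,Q\ge1$,
\[
\sum_{\substack{Q<q\le N^\theta\\ q\text{ squarefree}}}\frac1{\varphi(q)}\max_{b}\Bigl|\frac1N\sum_{n\le N}a(n)c_q(n-b)\Bigr|\ll Q^{-\delta}.
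\]
Both $\delta$ and the implied constant depend only on $C$, $K$, $k$ and $\theta$.
\end{thm}

Since $\one_{d\mid n}=d^{-1}\sum_{q\mid d}c_q(n)$, this is a Bombieri--Vinogradov theorem of level $\theta$ for every sequence in $\cP(C,K)$. Two ideas in the proof are borrowed. Taking a union bound over all blocks by means of a high moment is how one deduces Sarnak's conjecture from Chowla's \cite{S09}. The moment itself is estimated by an inequality of Montgomery and Vaughan \cite{MV}. The new step is to apply these to each dyadic range of moduli separately, with blocks whose length is a small power of the modulus.

We do not prove the Conjecture, since a sieve alone does not produce primes. But it follows from a statement about primes which involves no dynamics (see Section~\ref{sec:HL} for the precise form).

\begin{thm}\label{thm:HL}
Assume the Hardy--Littlewood conjecture \eqref{eq:HL}. Then $\nu_{x,N}\to\nu$ in Theorems~\ref{thm:main}, \ref{thm:unip} and \ref{thm:iet}. In particular, the Conjecture holds.
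\end{thm}

Under a Hardy--Littlewood hypothesis, Kanigowski and Radziwi\l\l{} \cite{KR} had obtained density of prime horocycle orbits for non-uniform lattices.

For two classes considered in \cite{LOYZ} no hypothesis is needed (the proof is in Section~\ref{sec:null}).

\begin{thm}\label{thm:pnt}
Every point of a minimal null system, and every point of a graph map with zero topological entropy, satisfies the prime number theorem.
\end{thm}

The following remains open.

\begin{que}
In Theorem~\ref{thm:main}, can one prove unconditionally that $\{f^p(x): p\text{ prime}\}$ is dense in the support of $\nu$?
\end{que}

\section{Preliminaries}
We write $\mu$ and $\Lambda$ for the M\"obius and von Mangoldt functions, $\omega(q)$ for the number of distinct prime factors of $q$, and $\sigma(q)$ for the sum of its divisors. The least prime factor of $n$ is $P^-(n)$, with $P^-(1)=\infty$. Put $e(t)=e^{2\pi it}$ and
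\[
P(y)=\prod_{p\le y}p,\qquad V(y)=\prod_{p\le y}\Bigl(1-\frac1p\Bigr).
\]
The symbol $\sum^\flat$ denotes a sum over squarefree integers. For a periodic function $F$ on $\Z$, we denote by $\E F$ its mean over a period and put $\|F\|_2=(\E|F|^2)^{1/2}$.

\subsection{Sequences of polynomial complexity}
A \emph{block of length $H$} is a vector $w\in\C^H$ with $|w_h|\le1$ for all $h$.

\begin{defn}\label{def:P}
Let $C\ge0$ and $K\ge1$. A sequence $a\colon\N\to\C$ with $|a|\le1$ belongs to $\cP(C,K)$ if, for all $H\in\N$ and $0<\eps\le1$, there is a set $\cW$ of at most $K\eps^{-K}H^C$ blocks of length $H$ such that each vector $(a(n+1),\dots,a(n+H))$ is within $\eps$ of an element of $\cW$ in the maximum norm.
\end{defn}

If $(X,f)$ has polynomial complexity with exponent $C$ and $g\colon X\to[0,1]$ is Lipschitz, then $g(f^n(x))$ belongs to $\cP(C,K')$ for some $K'$.

\subsection{Ramanujan sums}
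We have
\[
c_q(n)=\sum_{\substack{t \bmod q\\ (t,q)=1}}e(tn/q)=\sum_{d\mid q}\mu(q/d)\,d\,\one_{d\mid n}.
\]
Checking one prime at a time, we get
\begin{equation}\label{eq:cramer}
\Lambda_y(n):=V(y)^{-1}\one_{(n,P(y))=1}=\sum_{q\mid P(y)}\frac{\mu(q)}{\varphi(q)}c_q(n).
\end{equation}

We say that a function on $\Z$ has \emph{mass} at most $B$ if it is a linear combination of indicators of residue classes whose coefficients have absolute sum at most $B$. Mass is submultiplicative. The average of such a function over $N$ consecutive integers differs from its mean by at most $B/N$.

Let $2\le Q\le N$ and $F(n)=\sum^\flat_{q\le 2Q}\rho_qc_q(n-b_q)$, where $|\rho_q|\le1/\varphi(q)$. The standard bounds $\sum^\flat_{q\le Q}\sigma(q)/\varphi(q)\ll Q$ and $\sum^\flat_{q\le Q}2^{\omega(q)}/\varphi(q)\ll(\log Q)^2$ give
\begin{equation}\label{eq:trivial}
F\text{ has mass }O(Q),\qquad |F|\le 2Q,\qquad \frac1N\sum_{n\le2N}|F(n)|\ll(\log Q)^2 .
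\end{equation}

\subsection{The linear sieve}
We use the following form of the linear sieve \cite[Chapters 11 and 12]{FI}.

\begin{thm}\label{thm:sieve}
Let $P$ be a product of distinct primes not exceeding $z$, let $D\ge z^2$ and $s=\log D/\log z$, and put $V=\prod_{p\mid P}(1-1/p)$. There are numbers $\lambda^\pm_d\in[-1,1]$, supported on the divisors $d\le D$ of $P$, such that
\[
\sum_{d\mid n}\lambda_d^-\le\one_{(n,P)=1}\le\sum_{d\mid n}\lambda_d^+
\]
for all $n$ and, uniformly as $D\to\infty$,
\[
(F_-(s)-o(1))V\le\sum_d\frac{\lambda_d^-}d\le V\le\sum_d\frac{\lambda_d^+}d\le(F_+(s)+o(1))V .
\]
Here $0\le F_-\le1\le F_+\le F_+(2)=e^\gamma$ on $[2,\infty)$, where $\gamma$ is Euler's constant. Moreover, $F_-(s)>0$ for $s>2$, and $F_\pm(s)\to1$ as $s\to\infty$.
\end{thm}

\subsection{The \texorpdfstring{$\omega$}{omega}-limit sets of graph maps}
A \emph{cycle of graphs of period $m$} is a union of $m$ disjoint subgraphs which are permuted cyclically. The next result is due to Blokh; see \cite{RS} and \cite[Sections 2.2 and 3.1]{LOYZ}.

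\begin{thm}\label{thm:blokh}
Let $f$ be a graph map with zero topological entropy. For each point $x$ one of the following holds:
\begin{enumerate}
\item[(a)] the orbit of $x$ converges to a periodic orbit;
\item[(b)] it enters cycles of graphs of arbitrarily large periods;
\item[(c)] it enters a cycle of graphs of some period $m$, and for each component $Z$ of the cycle there are an irrational $\alpha$ and a continuous surjection $\psi\colon Z\to\R/\Z$ with connected fibres such that $\psi\circ f^m=\psi+\alpha$.
\end{enumerate}
\end{thm}

\section{Polynomial complexity and level of distribution}
Fix $C$, $K$ and an even integer $k>2C$. Implied constants may depend on them and on $\theta$. Put
\[
\beta=\frac{1}{K+1}\Bigl(\frac12-\frac Ck\Bigr)>0 .
\]

\subsection{Correlations and moments}
The complexity bound is used only in the following lemma.

\begin{lem}\label{lem:transfer}
Let $H\le N$ be positive integers, $F\colon\N\to\C$ and $M>0$. Assume that $\frac1N\sum_{n\le2N}|F(n)|\le M$ and that
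\[
\frac1N\sum_{n\le N}\Bigl|\sum_{h\le H}w_hF(n+h)\Bigr|^k\le M^kH^{k/2}
\]
for every block $w$ of length $H$. Then for all $a\in\cP(C,K)$,
\[
\Bigl|\frac1N\sum_{n\le N}a(n)F(n)\Bigr|\ll MH^{-\beta}+\frac HN\max_{n\le2N}|F(n)| .
\]
\end{lem}
\begin{proof}
Up to the last error term, the average equals
\[
\frac1{NH}\sum_{n\le N}\sum_{h\le H}a(n+h)F(n+h).
\]
Take $\cW$ from Definition~\ref{def:P} with $\eps=H^{-\beta}$, and put $S_w(n)=\sum_{h\le H}w_hF(n+h)$. By H\"older's inequality, the modulus of the last expression is at most
\[
\eps M+\frac1{NH}\sum_{n\le N}\max_{w\in\cW}|S_w(n)|
\le\eps M+\frac1H\Bigl(\sum_{w\in\cW}\frac1N\sum_{n\le N}|S_w(n)|^k\Bigr)^{1/k}.
\]
The second term is at most $K\eps^{-K}H^{C/k-1/2}M=KMH^{-\beta}$.
\end{proof}

The next lemma is the inequality of Montgomery and Vaughan \cite{MV}. We include its short proof.

\begin{lem}\label{lem:MV}
Let $q_1,\dots,q_k$ be squarefree, with least common multiple $L$. Let $S_i$ be a linear combination of the functions $e(tn/q_i)$ with $(t,q_i)=1$. Then
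\[
|\E\, S_1\cdots S_k|\le\frac{(q_1\cdots q_k)^{1/2}}{L}\prod_{i=1}^k\|S_i\|_2 .
\]
\end{lem}
\begin{proof}
View the $S_i$ as functions of the independent variables $n\bmod p$, $p\mid L$. Let $j_p$ be the number of indices $i$ with $p\mid q_i$. If $j_p=1$ for some $p$, then averaging over $n\bmod p$ gives zero. So assume that $j_p\ge2$ for all $p\mid L$.

For $j\ge2$ functions $v_i$ on $\Z/p\Z$ we have
\[
\frac1p\sum_t\prod_{i=1}^j|v_i(t)|\le\frac1p\prod_{i=1}^j\Bigl(\sum_t|v_i(t)|^2\Bigr)^{1/2}=p^{j/2-1}\prod_{i=1}^j\|v_i\|_2 .
\]
Apply this in the variable $n\bmod p$, keeping the others fixed. It replaces each $|S_i|$ by its quadratic mean in that variable, which has the same $L^2$ norm, at the cost of a factor $p^{j_p/2-1}$. Doing so for all $p\mid L$ gives the result, because $\prod_pp^{j_p/2-1}=(q_1\cdots q_k)^{1/2}/L$.
\end{proof}

\begin{lem}\label{lem:moment}
Let $y\ge2$, $H\in\N$ and
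\[
F(n)=\sum_{q\mid P(y),\ q\ge H}\rho_qc_q(n-b_q),\qquad|\rho_q|\le1/\varphi(q).
\]
For every block $w$ of length $H$,
\[
\E\Bigl|\sum_{h\le H}w_hF(n+h)\Bigr|^k\ll H^{k/2}(\log 2y)^{2^k}.
\]
\end{lem}
\begin{proof}
Put $S_q(n)=\sum_{h\le H}w_hc_q(n+h-b_q)$. This function and its conjugate are of the form considered in Lemma~\ref{lem:MV}. Since $H\le q$, Parseval's identity gives
\[
\|S_q\|_2^2=\sum_{\substack{t\bmod q\\(t,q)=1}}\Bigl|\sum_{h\le H}w_he(th/q)\Bigr|^2\le qH .
\]
Expand the $k$th power and apply Lemma~\ref{lem:MV}. The moment is at most $H^{k/2}$ times
\[
\sum_{q_1,\dots,q_k\mid P(y)}\frac1{\operatorname{lcm}(q_1,\dots,q_k)}\prod_{i=1}^k\frac{q_i}{\varphi(q_i)}
=\prod_{p\le y}\Bigl(1+\frac{2^k-1}p+O(p^{-2})\Bigr).
\]
Mertens' theorem completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:level}}
Each term of the sum is at most $1$. So it is enough to bound the part with $Q<q\le2Q$ by $O(Q^{-\delta})$ when $2\le Q\le N^\theta$, and then to sum over dyadic ranges. For suitable $b_q$ and $|\rho_q|\le1/\varphi(q)$ this part equals $\frac1N\sum_{n\le N}a(n)F(n)$, where
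\[
F(n)=\sideset{}{^\flat}\sum_{Q<q\le2Q}\rho_qc_q(n-b_q).
\]

Fix $\eta\in(0,1)$ with $\theta k(1+\eta)\le1$ and put $H=\lfloor Q^\eta\rfloor$. Then $H\le Q$ and $(HQ)^k\le N$. Let $w$ be a block of length $H$. By \eqref{eq:trivial}, the function $|\sum_hw_hF(n+h)|^k$ has mass $O((HQ)^k)$. Hence its average over $n\le N$ is within $O(1)$ of its mean, and Lemma~\ref{lem:moment} applies to the mean with $y=2Q$.

Thus the hypotheses of Lemma~\ref{lem:transfer} hold with $M\ll(\log Q)^{2^k}$. Since $HQ/N\le1/Q$, we obtain
\[
\Bigl|\frac1N\sum_{n\le N}a(n)F(n)\Bigr|\ll Q^{-\eta\beta}(\log Q)^{2^k}+Q^{-1}\ll Q^{-\eta\beta/2}.
\]
The theorem follows with $\delta=\eta\beta/2$.\qed

\section{Almost primes and non-concentration of primes}
\subsection{Sieving a sequence of polynomial complexity}
Fix $0<\theta_0<\theta<1/k$, and take $\delta$ from Theorem~\ref{thm:level}. For $a\in\cP(C,K)$ put
\[
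A_N(q)=\frac1N\sum_{n\le N}a(n)c_q(n),\qquad
\fS_N=\sum_{q\le N^\theta}\frac{\mu(q)}{\varphi(q)}A_N(q).
\]
By Theorem~\ref{thm:level}, the terms with $q>Q$ have absolute sum $O(Q^{-\delta})$, uniformly in $N$. In particular $\fS_N$ is bounded.

If $a$ has the same mean value $m$ along every arithmetic progression, then $A_N(1)\to m$ and $A_N(q)\to0$ for each $q>1$. Hence in this case
\begin{equation}\label{eq:limit}
\fS_N\to m .
\end{equation}

We sieve out the small primes first, since nothing quantitative is known about small moduli.

\begin{lem}\label{lem:presieve}
Let $N$ be large, $Y=(\log N)^{10/\delta}$ and $2\le y\le Y$. Put
\[
T_d=\sum_{\substack{n\le N,\ d\mid n\\(n,P(y))=1}}a(n).
\]
There is a number $X_0=NV(y)\bigl(\fS_N+O(y^{-\delta})\bigr)$ such that
\[
\sideset{}{^\flat}\sum_{d\le N^{\theta_0},\ P^-(d)>Y}\Bigl|T_d-\frac{X_0}d\Bigr|\ll\frac N{(\log N)^9}.
\]
\end{lem}
\begin{proof}
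Put $P=P(y)$ and $L=\lfloor(\log\log N)^2\rfloor$. For every fixed $B$,
\[
\tau:=\sum_{r\mid P,\ \omega(r)>L}\frac1r\le2^{-L}\prod_{p\le Y}\Bigl(1+\frac2p\Bigr)\ll_B(\log N)^{-B}.
\]
Let $\mathcal R$ be the set of $r\mid P$ with $\omega(r)\le L$. By Bonferroni's inequalities, $\one_{(n,P)=1}$ differs from $\sum_{r\in\mathcal R,\,r\mid n}\mu(r)$ by at most the number of common divisors $r$ of $n$ and $P$ with $\omega(r)=L+1$. Using $\one_{dr\mid n}=(dr)^{-1}\sum_{q\mid dr}c_q(n)$, for $d$ as in the statement we get
\begin{equation}\label{eq:Td}
T_d=\frac Nd\sum_{r\in\mathcal R}\frac{\mu(r)}r\sum_{q\mid dr}A_N(q)+O\Bigl(\frac{N\tau}d\Bigr).
\end{equation}

The products $dr$ are distinct and squarefree, and $dr\le N^{\theta_0}Y^L\le N^\theta$. So the terms with $q>Y$, summed in absolute value over all $d$, contribute
\[
\ll N\log N\sideset{}{^\flat}\sum_{Y<q\le N^\theta}\frac{|A_N(q)|}q\ll NY^{-\delta}\log N=\frac N{(\log N)^9}.
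\]

If $q\le Y$ divides $dr$, then it divides $r$. The terms with $q\le Y$ therefore give $X_0/d$, where
\[
X_0=N\sum_{q\mid P,\ q\le Y}A_N(q)\sum_{r\in\mathcal R,\ q\mid r}\frac{\mu(r)}r .
\]
The inner sum is $V(y)\mu(q)/\varphi(q)+O(\tau)$, and $|A_N(q)|\le q$. Hence
\[
X_0=NV(y)\sum_{q\mid P,\ q\le Y}\frac{\mu(q)}{\varphi(q)}A_N(q)+O(N\tau Y^2).
\]
The last sum contains every squarefree $q\le y$, so it is $\fS_N+O(y^{-\delta})$. The errors involving $\tau$, here and in \eqref{eq:Td}, are smaller than required.
\end{proof}

\begin{prop}\label{prop:sieve}
Let $a\in\cP(C,K)$ take values in $[0,1]$. Let $z=z(N)\to\infty$ with $z\le N^{\theta_0/2}$, and put $s=\theta_0\log N/\log z$. Then
\[
F_-(s)\fS_N-o(1)\le\frac1{NV(z)}\sum_{n\le N,\ P^-(n)>z}a(n)\le F_+(s)\fS_N+o(1).
\]
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:presieve} with $y=\min(z,Y)$. The term $d=1$ gives
\[
T_1=NV(y)(\fS_N+o(1)).
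\]
As $T_1\ge0$, we have $\fS_N\ge-o(1)$. If $z\le Y$, the sum in the statement is $T_1$ and we are done.

If $z>Y$, take the weights of Theorem~\ref{thm:sieve} for the primes in $(Y,z]$, with $D=N^{\theta_0}$. Since $a\ge0$, the sum lies between the two numbers
\[
\sum_d\lambda_d^\pm T_d=X_0\sum_d\frac{\lambda_d^\pm}d+O\Bigl(\frac N{(\log N)^9}\Bigr).
\]
Now use $X_0=NV(Y)(\fS_N+o(1))$, Theorem~\ref{thm:sieve} with $V=V(z)/V(Y)$, and $V(z)\gg1/\log N$.
\end{proof}

\begin{prop}\label{prop:seq}
Let $a\in\cP(C,K)$ take values in $[0,1]$ and have mean value $m$ along every arithmetic progression. Then:
\begin{enumerate}
\item $\limsup_{N}\frac1{\pi(N)}\sum_{p\le N}a(p)\le2km$;
\item if $m>0$, then for large $N$ the sum of $a(n)$ over the integers $n\le N$ with at most $2k$ prime factors is $\gg N/\log N$;
\item if $z\to\infty$ and $\log z=o(\log N)$, then the average of $a$ over $\{n\le N:P^-(n)>z\}$ tends to $m$.
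\end{enumerate}
\end{prop}
\begin{proof}
We use Proposition~\ref{prop:sieve}, \eqref{eq:limit} and $V(z)\sim e^{-\gamma}/\log z$.

(1) Take $z=N^{\theta_0/2}$, so that $s=2$. Then
\[
\sum_{p\le N}a(p)\le z+\Bigl(\frac{2m}{\theta_0}+o(1)\Bigr)\frac N{\log N},
\]
and $\theta_0$ can be taken arbitrarily close to $1/k$.

(2) Take $z=N^{1/(2k+1)}$ and $\theta_0>2/(2k+1)$. Then $s>2$ is fixed, so $F_-(s)>0$. An integer $n\le N$ with $P^-(n)>z$ has at most $2k$ prime factors.

(3) Here $s\to\infty$. Apply Proposition~\ref{prop:sieve} both to $a$ and to the constant sequence $1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}, \ref{thm:unip} and \ref{thm:iet}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:seq} to $a(n)=g(f^n(x))$, where $g\colon X\to[0,1]$ is Lipschitz and $m=\int g\,d\nu$. Conclusions (1) and (3) follow by uniform approximation. For (2), choose $g\le\one_U$ with $m>0$.
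\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unip}]
First we check that $x$ is totally generic. Let $q\ge1$. By Ratner's theorem \cite{Ra}, the closure of $\{u^{qn}x\}$ is the orbit $G_qx$ of a closed subgroup $G_q$, and the sequence is equidistributed with respect to the $G_q$-invariant probability measure on it. Finitely many translates of $G_qx$ cover $G/\Gamma$. So $\dim G_q=\dim G$, and $G_q=G$ because $G$ is connected.

Next we bound the complexity. Let $g\colon G/\Gamma\to[0,1]$ be smooth and compactly supported. Its lift to $G$ is Lipschitz for a right-invariant Riemannian metric $\varrho$. The metric
\[
\varrho_H(v,v')=\max_{|h|\le H}\varrho(u^hv,u^hv')
\]
is also right-invariant. Choose a Jordan basis $(\xi_{j,i})_{0\le i<m_j}$ of the Lie algebra, so that $\|\Ad(u^h)\xi_{j,i}\|\ll(1+|h|)^i$. For a small constant $c>0$, the $\varrho_H$-ball of radius $\eps$ about the identity contains $\exp(\sum t_{j,i}\xi_{j,i})$ whenever all $|t_{j,i}|\le c\eps H^{-i}$. Its Haar measure is therefore $\gg\eps^{\dim G}H^{-J}$. By considering a maximal separated set, we see that a fixed compact subset of $G$ has an $\eps$-net for $\varrho_H$ with $O(\eps^{-\dim G}H^J)$ points. We take a compact set whose image contains the support of $g$.

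Suppose that the vector $(g(u^{n+h}x))_{h\le H}$ is not zero. Then $u^{n+h_0}x$ lies in the support of $g$ for some $h_0\le H$, and the vector is determined up to $O(\eps)$ by $h_0$ and a point of the net. So $g(u^nx)$ and $1-g(u^nx)$ belong to $\cP(J+1,K)$ for some $K$. If $G/\Gamma$ is compact, we can cover all of it and always take $h_0=1$, which gives the exponent $J$.

Apply Proposition~\ref{prop:seq} with $k=2J+4$, or with $k=2J+2$ in the compact case. The bound for $1-g$ shows that no mass escapes, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iet}]
Since all powers of $f$ are uniquely ergodic, every point is totally generic for the Lebesgue measure. Let $g$ be a step function with values in $[0,1]$. The map $t\mapsto(g(f^h(t)))_{h\le H}$ is a step function with $O(H)$ steps, so $g(f^n(x))$ belongs to $\cP(1,K)$ for some $K$. Apply Proposition~\ref{prop:seq} with $k=4$, and approximate continuous functions by step functions.
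\end{proof}

\section{The Hardy--Littlewood conjecture and prime orbits}\label{sec:HL}
We assume the Hardy--Littlewood conjecture in the following form. For all $j,B\in\N$, uniformly for $q\le(\log N)^B$, residues $b\bmod q$ and distinct positive integers $h_1,\dots,h_j\le(\log N)^B$,
\begin{equation}\label{eq:HL}
\frac1N\sum_{\substack{n\le N\\n\equiv b\,(q)}}\prod_{i=1}^j\Lambda(n+h_i)
=\lim_{y\to\infty}\E\Bigl(\one_{n\equiv b\,(q)}\prod_{i=1}^j\Lambda_y(n+h_i)\Bigr)+O_{j,B}\bigl((\log N)^{-B}\bigr).
\end{equation}
The limit is the usual singular series. Only $j\le k$ will be used. The computation of moments from \eqref{eq:HL} is in the spirit of \cite{Ga,MS}.

\begin{prop}\label{prop:HL}
If \eqref{eq:HL} holds and $a\in\cP(C,K)$, then $\frac1N\sum_{n\le N}\Lambda(n)a(n)=\fS_N+o(1)$.
\end{prop}
\begin{proof}
Fix $A$ with $A\beta>2^k$, and put
\[
H=\lfloor(\log N)^A\rfloor,\qquad y=\exp\bigl(\sqrt{\log N}\bigr),\qquad
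\Lambda^\sharp=\sum_{q\le H}\frac{\mu(q)}{\varphi(q)}c_q .
\]
By Theorem~\ref{thm:level}, $\frac1N\sum_{n\le N}\Lambda^\sharp(n)a(n)=\fS_N+o(1)$. Let $\Lambda'$ be the restriction of $\Lambda$ to the primes; higher prime powers are negligible both here and in \eqref{eq:HL}. Put $F=\Lambda'-\Lambda^\sharp$. By \eqref{eq:trivial} and Lemma~\ref{lem:transfer}, it is enough to show that
\begin{equation}\label{eq:HLmoment}
\frac1N\sum_{n\le N}\Bigl|\sum_{h\le H}w_hF(n+h)\Bigr|^k\ll H^{k/2}(\log N)^{2^k}
\end{equation}
for every block $w$ of length $H$.

For $t\in[\sqrt N,N]$ consider the following random model, with expectation $\E_t$. Choose $n$ uniformly modulo $P(y)$. Given $n$, choose independent $\xi_1,\dots,\xi_H\in\{0,\log t\}$ such that $\xi_h$ has mean $\Lambda_y(n+h)$. This is possible for large $N$, because $\Lambda_y\ll\sqrt{\log N}$.

Expand the $k$th power in \eqref{eq:HLmoment}. By \eqref{eq:trivial} we obtain a linear combination, with coefficients of absolute sum $O(H^{2k})$, of terms
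\[
\one_{n\equiv b\,(q)}\prod_{i=1}^j\Lambda'(n+h_i)^{l_i}.
\]
Here $q\le H^k$ divides $P(y)$, the $h_i$ are distinct, $l_i\ge1$ and $\sum l_i\le k$. Each prime $p>y$ contributes the factor $(1-j/p)(1-1/p)^{-j}$ to the singular series, so stopping at $y$ changes it by a factor $1+O(1/y)$. By \eqref{eq:HL} and partial summation, the average of the term over $n\le N$ is, up to $O_B((\log N)^{-B})$ for every $B$,
\begin{multline*}
\frac1N\int_{\sqrt N}^N(\log t)^{\sum(l_i-1)}\,\E\Bigl(\one_{n\equiv b\,(q)}\prod_i\Lambda_y(n+h_i)\Bigr)dt\\
=\frac1N\int_{\sqrt N}^N\E_t\Bigl(\one_{n\equiv b\,(q)}\prod_i\xi_{h_i}^{l_i}\Bigr)dt .
\end{multline*}
Summing the terms again, we find that the left side of \eqref{eq:HLmoment} equals
\[
\frac1N\int_{\sqrt N}^N\E_t\Bigl|\sum_{h\le H}w_h\bigl(\xi_h-\Lambda^\sharp(n+h)\bigr)\Bigr|^kdt+O(1).
\]

Split the inner sum as
\[
\sum_hw_h\bigl(\xi_h-\Lambda_y(n+h)\bigr)+\sum_hw_h(\Lambda_y-\Lambda^\sharp)(n+h).
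\]
Given $n$, the first sum has independent centred terms of modulus at most $\log N$, so its $k$th moment is $O(H^{k/2}(\log N)^k)$. By \eqref{eq:cramer}, $\Lambda_y-\Lambda^\sharp$ involves only the moduli $q\mid P(y)$ with $q>H$. So Lemma~\ref{lem:moment} bounds the $k$th moment of the second sum by $O(H^{k/2}(\log N)^{2^k})$. This proves \eqref{eq:HLmoment}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HL}]
Let $a$ be one of the sequences used in the proofs of Theorems~\ref{thm:main}--\ref{thm:iet}. By Proposition~\ref{prop:HL} and \eqref{eq:limit}, we have $\frac1N\sum_{n\le N}\Lambda(n)a(n)\to m$. Removing the logarithmic weights gives $\frac1{\pi(N)}\sum_{p\le N}a(p)\to m$, and so $\nu_{x,N}\to\nu$. The Conjecture follows because a non-periodic horocycle orbit is dense along the integers \cite{DS}.
\end{proof}

\section{Null systems and graph maps}\label{sec:null}
\subsection{Null systems}
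A system is \emph{null} if its topological sequence entropy vanishes along every sequence. We need two known facts. First, a minimal null system is uniquely ergodic \cite{HLSY}. Second, in a null system, for every finite open cover $\mathcal U$ the least cardinality of a subcover of $\bigvee_{i=1}^jf^{-t_i}\mathcal U$ is $e^{o(j)}$, uniformly in $t_1,\dots,t_j$ \cite{HY}.

We also use the theorem of Green and Tao \cite{GT10} that the Hardy--Littlewood asymptotic holds for systems of affine forms of complexity at most two. The argument below is a weighted version of the symmetrization of Vapnik and Chervonenkis \cite{VC}.

\begin{prop}\label{prop:null}
Let $(X,f)$ be null, $x\in X$, and $g\colon X\to[0,1]$ continuous. Then
\[
\lim_{y\to\infty}\limsup_{N\to\infty}\Bigl|\frac1N\sum_{n\le N}(\Lambda(n)-\Lambda_y(n))g(f^n(x))\Bigr|=0 .
\]
\end{prop}
\begin{proof}
Fix $\eps\in(0,1)$. There is $j\ge\eps^{-2}$ such that, for any $t_1,\dots,t_j$, the vectors $(g(f^{t_i}(x')))_{i\le j}$, $x'\in X$, lie within $\eps$ of a set of at most $e^{\eps^2j}$ blocks.

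Let $W=P(y)$ and $1\le b\le W$ with $(b,W)=1$. Put
\[
\ell(n)=V(y)\Lambda(Wn+b),\qquad a(n)=g(f^{Wn+b}(x)),\qquad
\Delta=\frac1M\sum_{n\le M}(\ell(n)-1)a(n).
\]
After averaging over $b$, it is enough to show that $\limsup_M|\Delta|\ll\eps+O_j(y^{-1/2})$.

Choose integers $1\le n\le M$ and $1\le t_1,\dots,t_j\le\eps M$, and signs $\xi\in\{\pm1\}^j$, uniformly and independently. Put
\[
R=\prod_{i:\,\xi_i=1}\ell(n+t_i),\qquad
I=\E_{n,t,\xi}\Bigl(R\cdot\frac1j\sum_{i=1}^j\xi_ia(n+t_i)\Bigr).
\]
By the prime number theorem in arithmetic progressions, $\E_{t_i}\ell(n+t_i)=1+o(1)$ uniformly in $n\le M$. In the $i$th term of $I$, average first over $\xi$ and over the $t_{i'}$ with $i'\ne i$. This gives
\[
I=\tfrac12\E_{n,t_1}\bigl((\ell(n+t_1)-1)a(n+t_1)\bigr)+o(1)=\tfrac12\Delta+O(\eps)+o(1).
\]

On the other hand, for each $t$ the vectors $(a(n+t_i))_{i\le j}$ lie within $\eps$ of a set $\cW_t$ of at most $e^{\eps^2j}$ blocks. Put $Z=\max_{w\in\cW_t}|\frac1j\sum_i\xi_iw_i|$. Then $Z\le1$, $Z$ does not depend on $n$, and $\E_\xi Z\ll\eps$ by Hoeffding's inequality. Hence
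\[
|I|\le\E_{t,\xi}\bigl((\eps+Z)\,\E_nR\bigr)\ll\eps+\E_{t,\xi}|\E_nR-1| .
\]

For fixed $\xi$, expanding $\E_t(\E_nR-1)^2$ leads to subsystems of the system of forms
\[
W(n+t_i)+b,\qquad W(n'+t_i)+b\qquad(1\le i\le j).
\]
This system has complexity at most one: the forms other than $W(n+t_i)+b$ split into those not involving $n$ and those not involving $t_i$, and similarly for $n'$. The local factors at $p\le y$ cancel the powers of $V(y)$, and those at $p>y$ are $1+O_j(p^{-2})$. By \cite{GT10},
\[
\E_t(\E_nR-1)^2=O_j(1/y)+o(1).
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pnt}}
Let $g\colon X\to[0,1]$ be continuous. We must show that $\int g\,d\nu_{x,N}$ converges.

First let $(X,f)$ be minimal and null. For each $W$, the space is a finite union of minimal sets of $f^W$. They are null, hence uniquely ergodic. So $\frac1N\sum_{n\le N}\Lambda_y(n)g(f^n(x))$ converges for each $y$. By Proposition~\ref{prop:null}, $\frac1N\sum_{n\le N}\Lambda(n)g(f^n(x))$ converges too, and the logarithmic weights can be removed as before.

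Now let $f$ be a graph map with zero topological entropy. For each $\eps>0$ the graph contains a finite set whose complementary components have diameter less than $\eps$. So any family of disjoint subcontinua of diameter at least $\eps$ has at most $c(\eps)$ members, for some finite $c(\eps)$. We go through the cases of Theorem~\ref{thm:blokh}.

In case (a) the claim is the prime number theorem in arithmetic progressions.

In case (b), consider a cycle of period $m$ which the orbit enters. For large $n$, the component containing $f^n(x)$ depends only on $n\bmod m$, and distinct residues give distinct components. Each reduced residue class contains a proportion $1/\varphi(m)$ of the primes. Hence the upper and lower limits of $\int g\,d\nu_{x,N}$ differ by at most
\[
\sup_{d(x',x'')<\eps}|g(x')-g(x'')|+\frac{c(\eps)}{\varphi(m)} .
\]
Let $m\to\infty$ and then $\eps\to0$.

In case (c), fix a reduced class $b\bmod m$. For large primes $p$ in this class, $f^p(x)$ lies in a fixed component $Z$, and $\psi(f^p(x))=t_0+p\alpha/m$ for a constant $t_0$. These points are equidistributed in $\R/\Z$ by Vinogradov's theorem. Let $g^+(t)$ and $g^-(t)$ be the maximum and the minimum of $g$ on $\psi^{-1}(t)$. They are upper and lower semicontinuous, respectively. They agree outside a countable set, since only countably many fibres are non-degenerate. So the averages of $g(f^p(x))$ over this class converge to $\int g^+=\int g^-$. Summing over $b$ finishes the proof.\qed

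\begin{thebibliography}{99}
\bibitem{AFS} A. Avila, G. Forni and P. Safaee, \textit{Quantitative weak mixing for interval exchange transformations}, Geom. Funct. Anal. \textbf{33} (2023), 1--56.

\bibitem{DS} S. G. Dani and J. Smillie, \textit{Uniform distribution of horocycle orbits for Fuchsian groups}, Duke Math. J. \textbf{51} (1984), 185--194.

\bibitem{FKR} G. Forni, A. Kanigowski and M. Radziwi\l\l, \textit{Horocycle flows at product of two primes}, preprint, 2024.

\bibitem{FKL} K. Fr\k{a}czek, A. Kanigowski and M. Lema\'nczyk, \textit{Prime number theorem for regular Toeplitz subshifts}, Ergod. Th. Dynam. Sys. \textbf{42} (2022), 1446--1473.

\bibitem{FH} N. Frantzikinakis and B. Host, \textit{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. \textbf{187} (2018), 869--931.

\bibitem{FI} J. Friedlander and H. Iwaniec, \textit{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.

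\bibitem{Ga} P. X. Gallagher, \textit{On the distribution of primes in short intervals}, Mathematika \textbf{23} (1976), 4--9.

\bibitem{GT10} B. Green and T. Tao, \textit{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem{GT12} B. Green and T. Tao, \textit{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. \textbf{175} (2012), 541--566.

\bibitem{HLSY} W. Huang, S. Li, S. Shao and X. Ye, \textit{Null systems and sequence entropy pairs}, Ergod. Th. Dynam. Sys. \textbf{23} (2003), 1505--1523.

\bibitem{HXY} W. Huang, L. Xu and X. Ye, \textit{Polynomial mean complexity and logarithmic Sarnak conjecture}, Ergod. Th. Dynam. Sys. \textbf{44} (2024), 769--798.

\bibitem{HY} W. Huang and X. Ye, \textit{Combinatorial lemmas and applications to dynamics}, Adv. Math. \textbf{220} (2009), 1689--1716.

\bibitem{KLR} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, \textit{Prime number theorem for analytic skew products}, Ann. of Math. \textbf{199} (2024), 591--705.

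\bibitem{KR} A. Kanigowski and M. Radziwi\l\l, \textit{Density of orbits of horocycle flows at sub-quadratic polynomial times}, preprint.

\bibitem{LOYZ} J. Li, P. Oprocha, Y. Yang and T. Zeng, \textit{On dynamics of graph maps with zero topological entropy}, Nonlinearity \textbf{30} (2017), 4260--4276.

\bibitem{Ma} H. Masur, \textit{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982), 169--200.

\bibitem{Mc} T. McAdam, \textit{Almost-prime times in horospherical flows on the space of lattices}, J. Mod. Dyn. \textbf{15} (2019), 277--327.

\bibitem{MS} H. L. Montgomery and K. Soundararajan, \textit{Primes in short intervals}, Comm. Math. Phys. \textbf{252} (2004), 589--617.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \textit{On the distribution of reduced residues}, Ann. of Math. \textbf{123} (1986), 311--333.

\bibitem{Mu} C. M\"ullner, \textit{Automatic sequences fulfill the Sarnak conjecture}, Duke Math. J. \textbf{166} (2017), 3219--3290.

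\bibitem{OAI} OpenAI, \textit{Ordinary two-point correlations of multiplicative functions}, preprint, 2026.

\bibitem{Ra} M. Ratner, \textit{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem{RS} S. Ruette and L. Snoha, \textit{For graph maps, one scrambled pair implies Li-Yorke chaos}, Proc. Amer. Math. Soc. \textbf{142} (2014), 2087--2100.

\bibitem{S09} P. Sarnak, \textit{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, IAS.

\bibitem{SU} P. Sarnak and A. Ubis, \textit{The horocycle flow at prime times}, J. Math. Pures Appl. \textbf{103} (2015), 575--618.

\bibitem{St} L. Streck, \textit{Non-concentration of primes in $\Gamma\backslash\mathrm{PSL}_2(\R)$}, preprint, 2023.

\bibitem{VC} V. N. Vapnik and A. Ya. Chervonenkis, \textit{On the uniform convergence of relative frequencies of events to their probabilities}, Theory Probab. Appl. \textbf{16} (1971), 264--280.

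\bibitem{V82} W. A. Veech, \textit{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982), 201--242.

\bibitem{V84} W. A. Veech, \textit{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. \textbf{106} (1984), 1331--1359.
\end{thebibliography}
\end{document}
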